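\documentclass[reqno,12pt]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremAs}{Theorem A$^*$}
\newtheorem*{corollary*}{Corollary}
\newtheorem*{problem*}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\one}{\mathbf 1}
\newcommand{\M}{\mathsf M}
\newcommand{\ve}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\CD}{\mathcal D}
\newcommand{\CE}{\mathcal E}
\newcommand{\CG}{\mathcal G}
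\newcommand{\CK}{\mathcal K}
\newcommand{\CW}{\mathcal W}
\newcommand{\CX}{\mathcal X}
\newcommand{\CY}{\mathcal Y}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}

\begin{document}

\title[Intersective polynomials and nilpotent groups]{The Nilpotent Szemer\'edi Theorem for Pairwise Independent Jointly Intersective Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Frantzikinakis and Sclosa proved that pairwise independent jointly intersective polynomials are good for multiple recurrence of commuting transformations. We show that it suffices for the transformations to generate a nilpotent group, of any step, and we allow polynomials in any number of variables. Thus, for pairwise independent families, Leibman's nilpotent Szemer\'edi theorem holds exactly when there is no congruence obstruction. Without commutativity, the Host--Kra factors of one transformation need not be invariant under the others, and the finite towers of the commutative proof are lost. We work instead with primitive extensions of the whole action. A nil-plus-null decomposition with a uniform lower bound lets us carry weighted recurrence through inverse limits.
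\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

Furstenberg \cite{Fu77} derived Szemer\'edi's theorem from a multiple recurrence theorem for a measure-preserving transformation. His result was extended to commuting transformations by Furstenberg and Katznelson \cite{FK78}, and to polynomial iterates by Bergelson and Leibman \cite{BL96}. Leibman \cite{L98} then relaxed commutativity. He proved that if $T_1,\ldots,T_\ell$ generate a nilpotent group and the polynomials $p_1,\ldots,p_\ell$ vanish at zero, then
\begin{equation}\label{eq:corr}
\mu\big(A\cap T_1^{-p_1(n)}A\cap\cdots\cap T_\ell^{-p_\ell(n)}A\big)
\end{equation}
is positive on average whenever $\mu(A)>0$.

A common integer root is more than recurrence requires. By an \emph{integral polynomial} we mean a polynomial with rational coefficients that maps $\Z^m$ to $\Z$. A family of these is \emph{jointly intersective} if it has a common root modulo every positive integer. Finite rotations show that this condition is necessary. Bergelson, Leibman, and Lesigne \cite{BLL08} proved that it is sufficient for a single transformation, and conjectured the same for commuting transformations. Frantzikinakis and Kuca confirmed this for linearly independent polynomials \cite{FrKu25} and for $\ell=2$ \cite{FrKu25b}. Frantzikinakis and Sclosa \cite[Theorem A]{FS26} recently confirmed it for all \emph{pairwise independent} families in one variable. These are the families of non-constant polynomials in which $1,p_i,p_j$ are linearly independent for $i\ne j$.

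The proof in \cite{FS26} uses commutativity in two places. First, it starts from the theorem of \cite{FrKu25} that the Host--Kra factors of the individual transformations are characteristic. Koutsogiannis, Kuca, and Sun \cite{KKS26} have obtained such a theorem for $2$-step nilpotent groups and polynomials of distinct degrees, but these polynomials satisfy no linear relations. Second, recurrence is lifted along finite towers built from Host--Kra factors. This requires the factors of each $T_i$ to be invariant under every $T_j$, which already fails for the Heisenberg group.

We remove both uses of commutativity, and prove the theorem of Frantzikinakis and Sclosa for the same class of groups as in Leibman's theorem.

\begin{theoremA}
Let $T_1,\ldots,T_\ell$ be invertible measure-preserving transformations of a standard probability space $(X,\CX,\mu)$ that generate a nilpotent group. Let $p_1,\ldots,p_\ell$ be pairwise independent, jointly intersective integral polynomials on $\Z^m$. Then for every $A\in\CX$ with $\mu(A)>0$,
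\[
\lim_{N\to\infty}\frac1{N^m}\sum_{n\in\{1,\ldots,N\}^m}
\mu\big(A\cap T_1^{-p_1(n)}A\cap\cdots\cap T_\ell^{-p_\ell(n)}A\big)>0 .
\]
\end{theoremA}

The limit exists, and is the same along every F{\o}lner sequence, by \cite{W12,ZK16}. Some hypothesis on the group is needed, since for arbitrary pairs of transformations recurrence can fail along pairwise independent polynomials \cite{FLW12}. A version for vector-valued polynomials is given in Theorem A$^*$ below.

As an example, the polynomial $p(n)=(n^3-19)(n^2+n+1)$ is intersective and has no rational root. Theorem A applies to the family
\[
p(n),\quad np(n),\quad (n+1)p(n),\quad\ldots,\quad(n+\ell-2)p(n),
\]
any three members of which are linearly dependent, and to any $\ell$ elements of a group of unitriangular matrices acting on $X$.

The correspondence principle for amenable groups \cite{B00} turns Theorem A into the following statement.

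\begin{corollary*}
Let $G$ be a countable nilpotent group, let $E\subseteq G$ have positive upper Banach density, and let $a_1,\ldots,a_\ell\in G$. Let $p_1,\ldots,p_\ell$ be as in Theorem A. Then for a syndetic set of $n\in\Z^m$ there is $x\in G$ with
$x,\ a_1^{p_1(n)}x,\ \ldots,\ a_\ell^{p_\ell(n)}x\in E$.
\end{corollary*}

We have not been able to drop pairwise independence for general nilpotent actions; see Section~\ref{sec:beyond}. We do drop it when every $T_i$ has finite order in the sense of Host and Kra (Theorem~\ref{thm:structured}).

\subsection*{Notation}
We put $[N]=\{1,\ldots,N\}$, and $\E_{n\in\Phi}$ denotes the average over a finite set $\Phi$. Sub-$\sigma$-algebras are taken modulo null sets, with join $\vee$ and meet $\wedge$. Groups act on functions through Koopman operators, so that $Tf=f\circ T$. The standard basis of $\Z^r$ is $e_1,\ldots,e_r$.

\section{Overview of the proof}\label{sec:overview}

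From now on $G$ is a finitely generated torsion-free nilpotent group, realized as a group of upper unitriangular integer matrices. It acts on a standard probability space $(X,\CX,\mu)$. A \emph{factor} is a sub-$\sigma$-algebra that is invariant under all of $G$.

A map $g\colon\Z^m\to G$ is \emph{polynomial} if its entries are polynomials. Let $\fl(g)$ be the rational Lie algebra generated by the matrices
\[
\frac{\partial g}{\partial n_k}(n)\,g(n)^{-1},\qquad n\in\Z^m,\ k\in[m].
\]
We say that $g$ \emph{spans} an element $\tau\in G$ if $\log\tau\in\fl(g)$.

For $i\in[\ell]$ we fix a homomorphism $T_i\colon\Z^{r_i}\to G$, written $v\mapsto T_i^v$, and a polynomial map $P_i\colon\Z^m\to\Z^{r_i}$. We assume throughout that the coordinates of $P=(P_1,\ldots,P_\ell)$ are jointly intersective. Put $g_i(n)=T_i^{P_i(n)}$ and $g_0(n)=1$. We will prove the following more general form of Theorem A.

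\begin{theoremAs}
Suppose that $g_i^{-1}g_j$ spans every element of $T_i(\Z^{r_i})$ whenever $1\le i\le\ell$, $0\le j\le\ell$, and $i\neq j$. Then for every $A\in\CX$ with $\mu(A)>0$,
\[
\lim_{N\to\infty}\E_{n\in[N]^m}\int\one_A\cdot\prod_{i=1}^\ell T_i^{P_i(n)}\one_A\dd\mu>0 .
\]
\end{theoremAs}

The hypothesis holds if, for all $i\ne j$, the constant $1$ and the coordinates of $P_i$ and $P_j$ are linearly independent (Lemma~\ref{lem:span}). It also holds for distinct non-constant polynomials and a single transformation, which is the case treated in \cite{BLL08}.

\subsection{Reduction to Host--Kra factors}
For $\tau\in G$, let $\CZ(\tau)=\bigvee_s\CZ_s(\tau)$ be the join of its Host--Kra factors. For a homomorphism $T\colon\Z^r\to G$, put $\CZ(T)=\bigwedge_{k}\CZ(T^{e_k})$.

\begin{definition}
A \emph{dual function for $\tau$} is an $L^2$-limit
\begin{equation}\label{eq:dual}
F=\lim_{N\to\infty}\E_{n\in[N]^{k}}\prod_{j}h_j(n)f_j,
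\end{equation}
where $k\in\N$, the product is finite and possibly empty, $f_j\in L^\infty(\mu)$, and each $h_j\colon\Z^k\to G$ is a polynomial map that spans $\tau$. These functions generate a $\sigma$-algebra, denoted $\CD(\tau)$.
\end{definition}

Theorem A$^*$ is a consequence of the next two results.

\begin{theorem}\label{thm:dual}
For every $\tau\in G$ we have $\CD(\tau)=\CZ(\tau)$.
\end{theorem}

\begin{theorem}\label{thm:structured}
Let $A_0\in\CX$ and $A_i\in\CZ(T_i)$, $i\in[\ell]$, satisfy $\mu(A_0\cap\cdots\cap A_\ell)>0$. Then, with no independence hypothesis on the $P_i$,
\[
\lim_{N\to\infty}\E_{n\in[N]^m}\int\one_{A_0}\cdot\prod_{i=1}^\ell T_i^{P_i(n)}\one_{A_i}\dd\mu>0 .
\]
\end{theorem}

Theorem~\ref{thm:dual} takes the place of the seminorm estimates of \cite{FrKu25,KKS26}. It gives no bound on the order of the factor, and we need none. Theorem~\ref{thm:structured} is the nilpotent form of the structured recurrence theorem at the center of \cite{FS26}.

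\subsection{The main ingredients}
Both theorems are proved by induction over factors. The inductive step is supplied by the following proposition. Compactness over a factor is defined in Section~\ref{sec:compact}.

\begin{proposition}\label{prop:primitive}
For every factor $\CY\ne\CX$ there is a factor $\CY'\supsetneq\CY$ with the following property. For every $\tau\in G$ and $F\in L^\infty(\CD(\tau))$, the function $\E(F\mid\CY')$ is $\tau$-compact over $\CY$.
\end{proposition}

The extension is built in the same way as Leibman's primitive extensions \cite{L98}. The point of our formulation is that the functions $f_j$ in \eqref{eq:dual} need not be $\CY'$-measurable. We give a direct proof, by a form of Bergelson's PET induction \cite{B87}.

The proposition implies that $\CD(\tau)$ contains no non-trivial relatively mixing extension. To obtain Theorem~\ref{thm:dual}, we apply this fact in a larger system, in which $\tau$ is replaced by $\tau^a$ for a random large integer $a$. The resulting process is relatively Bernoulli over its Host--Kra part, as in Frantzikinakis's description of strongly stationary systems \cite{Fr04}.

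For Theorem~\ref{thm:structured} we adopt the main idea of \cite{FS26}, which is to avoid coloring theorems by carrying nilsequence weights through the induction. Compact extensions are then handled by the next result.

\begin{proposition}\label{prop:returns}
Let $\CY$ be a factor and $T\colon\Z^r\to G$ a homomorphism. Suppose that $u$ is $T(\Z^r)$-compact over $\CY$, and that $v\mapsto u(T^vx)$ is a nilsequence for almost every $x$. Then
\[
v\mapsto\E\big(|T^vu-u|^2\mid\CY\big)(x)
\]
is a nilsequence for almost every $x$.
\end{proposition}

For $r=1$ this is a variant of the Nil-Bohr returns theorem of \cite{FS26}, with a different and shorter proof.

Our induction is transfinite, so weights must also pass through inverse limits. This is the step that the finite towers of \cite{FS26} are designed to avoid. For it we refine the nil-plus-null decompositions of \cite{L15,FS26}: the average of a weight over the fibers of a factor satisfies a lower bound that does not depend on the factor (Proposition~\ref{prop:weights}).

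\subsection{Beyond pairwise independence}\label{sec:beyond}
The definitive statement would be a positive answer to the following problem, which we do not solve.

\begin{problem*}
Let $h_1,\ldots,h_\ell\colon\Z^m\to G$ be polynomial maps such that every finite index subgroup of $G$ contains $h_1(n),\ldots,h_\ell(n)$ for some $n$. Is $\int\one_A\prod_ih_i(n)\one_A\dd\mu$ positive on average whenever $\mu(A)>0$?
\end{problem*}

Our method does not reach \eqref{eq:corr} with two equal polynomials, because the factors $\CZ(T_i)$ are then no longer characteristic.

\section{Preliminaries}

\subsection{Nilpotent groups and polynomial maps}\label{sec:groups}
We use the following facts from Mal'cev's theory \cite{Segal}. Every finitely generated torsion-free nilpotent group has a matrix realization as above. A subgroup $H\le G$ is \emph{isolated} if $g^k\in H$ with $k\ge1$ implies $g\in H$. Every subgroup has finite index in an isolated one. If $H$ is isolated, then the rational span $\fh$ of $\log H$ is a Lie algebra, and $H=G\cap\exp\fh$. We put $\dim H=\dim\fh$. A proper inclusion of isolated subgroups therefore increases the dimension.

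Let $H$ be isolated and let $g\colon\Z^m\to G$ be polynomial. We say that $g$ is \emph{constant modulo $H$} if its values lie in one coset $Hc$. Two properties follow.
\begin{enumerate}
\item[(G1)] The set $\{n:g(n)\in H\}$ is cut out by polynomial equations. If it is not all of $\Z^m$, then it has density zero, and it is finite when $m=1$.
\item[(G2)] If $g$ is constant modulo $H$, then $H$ contains every element spanned by $g$. Indeed, $\log(gc^{-1})$ is a polynomial with values in $\fh$, so $\fl(g)\subseteq\fh$.
\end{enumerate}

Suppose the matrices have size $d$, and let $D\ge1$. Let $\CG_D$ be the group, under pointwise multiplication, of polynomial maps $\Z\to G$ whose entries on the $i$-th superdiagonal have degree at most $Di$. It contains the constants and the sequences $n\mapsto x^n$ for $x\in G$. Any given polynomial map $\Z\to G$ lies in $\CG_D$ for large $D$. Evaluation at $0,1,\ldots,Dd$ embeds $\CG_D$ in $G^{Dd+1}$. Hence $\CG_D$ is again finitely generated, torsion-free and nilpotent, and we realize it by block diagonal matrices.

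Let $S$ be the shift, so that $SgS^{-1}=g(\cdot+1)$. The group $\CG_D\rtimes\langle S\rangle$ is nilpotent. Indeed, it acts faithfully on the space of polynomial vectors $(q_1,\ldots,q_d)$ with $\deg q_i\le D(d-i)+1$, and this action is unitriangular in the monomial basis.

We use Walsh's theorem in the following form \cite{W12,ZK16}. For polynomial maps $h_j\colon\Z^k\to G$ and bounded functions $f_j$, the averages of $\prod_jh_j(n)f_j$ converge in $L^2$ along every F{\o}lner sequence, always to the same limit $F$. In particular,
\begin{equation}\label{eq:walsh}
\lim_{N\to\infty}\ \sup_{t\in\Z^k}\Big\lVert\E_{n\in[N]^k}\prod_jh_j(n+t)f_j-F\Big\rVert_2=0 .
\end{equation}

\subsection{Compact extensions}\label{sec:compact}
Let $\CY$ be a factor, with disintegration $(\mu_x)_{x\in X}$, and let $H\le G$. A function $u\in L^\infty(\mu)$ is \emph{$H$-compact over $\CY$} if for every $\ve>0$ there are finitely many $v_i\in L^\infty(\mu)$ such that every $hu$, $h\in H$, lies within $\ve$ in $L^2$ of a sum
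\begin{equation}\label{eq:zonotope}
\sum_ib_iv_i,\qquad b_i\in L^\infty(\CY),\quad|b_i|\le1 .
\end{equation}
If $u$ is measurable for an $H$-invariant $\sigma$-algebra $\CW\supseteq\CY$, then we may condition on $\CW$ and so take the $v_i$ to be $\CW$-measurable. For $H=\langle c\rangle$ we say \emph{$c$-compact}. The next lemma is standard (compare \cite[Chapter 6]{Fu81}), and we include its proof for this form of the definition.

\begin{lemma}\label{lem:compact}
The $H$-compact functions form the space $L^\infty(\CK(H))$ for a $\sigma$-algebra $\CK(H)\supseteq\CY$, and the following hold.
\begin{enumerate}[(i)]
\item We have $g\CK(H)=\CK(gHg^{-1})$. If $H$ has finite index in $H'$, then $\CK(H)=\CK(H')$.
\item If $c$ normalizes $H$, then $\CK(H)\wedge\CK(c)=\CK(\langle H,c\rangle)$.
\item Let $\CW\supseteq\CY$ be $c$-invariant and $f\in L^\infty(\CW)$. Consider the condition
\begin{equation}\label{eq:wm}
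\lim_{N\to\infty}\E_{n\in[N]}\norm{\E(f'\cdot c^nf\mid\CY)}_2=0 .
\end{equation}
It holds for $f'=\bar f$ if and only if it holds for all $f'\in L^\infty(\mu)$, if and only if $\E(f\mid\CW\wedge\CK(c))=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $H$-compact functions contain $L^\infty(\CY)$, and they are closed under sums, products, conjugation and bounded $L^2$-limits. This gives $\CK(H)$. Part (i) follows from the definition. For (ii), approximate $c^nu$ by \eqref{eq:zonotope} with $v_i\in L^\infty(\CK(H))$, and then approximate each $hv_i$.

For (iii), let $K=\lim_N\E_{n\in[N]}\,c^nf\otimes c^n\bar f$ on the relative product $X\times_{\CY}X$. The squares of the norms in \eqref{eq:wm} have limiting average $\int(f'\otimes\bar f')K$, which equals $\norm K_2^2$ for $f'=\bar f$. So both forms of \eqref{eq:wm} say that $K=0$. If they hold and $u$ is $c$-compact, then $\langle f,u\rangle=\langle c^nf,c^nu\rangle$ vanishes, by \eqref{eq:zonotope}. For the converse, put $u(x)=\int K(x,x')f(x')\dd\mu_x(x')$. This function is $\CW$-measurable, and $\langle u,f\rangle=\norm K_2^2$. It is also $c$-compact, because $K$ is invariant and can be approximated in $L^2$ by finite sums of bounded tensors.
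\end{proof}

\subsection{Host--Kra factors}
We need four facts, none of which assumes ergodicity. For the first three see \cite{HK05,HK18}; the second is also discussed in \cite[Section 5]{FS26}.
\begin{enumerate}
\item[(Z1)] The $\sigma$-algebra $\CZ(\tau)$ is generated by the functions
\[
\lim_{N\to\infty}\E_{n\in[N]^s}\prod_{\epsilon\in\{0,1\}^s\setminus\{0\}}\tau^{\epsilon\cdot n}f_\epsilon,\qquad s\in\N,\ f_\epsilon\in L^\infty(\mu).
\]
\item[(Z2)] If $\CW$ is $\tau$-invariant, then the conditional expectations on $\CW$ and on $\CZ_s(\tau)$ commute. The $s$-th Host--Kra factor of $(\CW,\tau)$ is $\CW\wedge\CZ_s(\tau)$.
\item[(Z3)] For bounded $f_k$, with $k$ in a finite set of integers, $\lim_N\E_{a\in[N]}\int\prod_k\tau^{ka}f_k\dd\mu$ does not change when each $f_k$ is replaced by $\E(f_k\mid\CZ(\tau))$.
\item[(Z4)] Let $T$ be a $\Z^r$-action and let $\CW\subseteq\CZ(T)$ be $T$-invariant. Then the bounded $\CW$-measurable functions $u$ for which $v\mapsto u(T^vx)$ is almost surely a nilsequence are dense in $L^1(\CW)$.
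\end{enumerate}

For $r=1$, fact (Z4) follows from \cite[Proposition 3.1]{CFH11}. In general, (Z2) shows that $\CW\wedge\bigwedge_k\CZ_s(T^{e_k})$ increases to $\CW$. By the concatenation theorem of Tao and Ziegler \cite{TZ16}, a $\Z^r$-system that has finite order for each generator has finite order for the whole action. By the theorem of Jamneshan and Machado \cite{JM26} (see also \cite[Section 6]{FS26}), such a system is an inverse limit of measurable bundles of nilsystems. The fiberwise continuous functions on these bundles have the required property.

The functions in (Z1) are dual functions for $\tau$, so
\begin{equation}\label{eq:ZinD}
\CZ(\tau)\subseteq\CD(\tau).
\end{equation}
A product of dual functions is a dual function, as one sees by using disjoint sets of variables. Hence their linear span is dense in $L^2(\CD(\tau))$. Also, $\fl(\tau^{\pm1}h)=\tau^{\pm1}\fl(h)\tau^{\mp1}$, so $\CD(\tau)$ is $\tau$-invariant.

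\subsection{Nilsequences and weights}\label{sec:nil}
Let $Z=L/\Lambda$ be a nilmanifold, with $L$ connected and simply connected. There are countably many of these up to isomorphism. A \emph{basic nilsequence} on $\Z^m$ is a sequence $\Psi(a^nz)$, where $\Psi\in C(Z)$, $z\in Z$, and $n\mapsto a^n$ is a homomorphism $\Z^m\to L$. A \emph{nilsequence} is a uniform limit of basic ones.

We use the following results of Leibman \cite{L05a,L05b}. Allowing other nilmanifolds, or polynomial orbits, does not enlarge the class of nilsequences. In particular, this class is closed under composition with polynomial maps between lattices. The closure of $\{a^nz\}$ is an orbit of a closed subgroup of $L$, and the sequence is equidistributed for the invariant measure on that orbit. Consequently every nilsequence $\psi$ has a mean $\M(\psi)=\lim_N\E_{n\in[N]^m}\psi(n)$, and $\M(\psi)>0$ if $\psi$ is non-negative and not identically zero. A bounded sequence $e$ is \emph{null} if $\M(|e|)=0$.

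Joint intersectivity enters only through \cite[Proposition 2.4]{BLL08}: for every nilmanifold $Z=L/\Lambda$, homomorphism $a\colon\Z^{r_1+\cdots+r_\ell}\to L$ and point $z\in Z$, the closure of $\{a^{P(n)}z:n\in\Z^m\}$ contains $z$. Applying this to products of nilmanifolds, we see that the sets $\{n:|\psi(P(n))-\psi(0)|<\ve\}$, with $\psi$ a nilsequence and $\ve>0$, have the finite intersection property. Fix an ultrafilter on $\Z^m$ containing all of them, and let $\xi$ denote the limit along it. Then
\begin{equation}\label{eq:xi}
\xi(\psi\circ P_i)=\psi(0)\qquad\text{for every nilsequence $\psi$ on $\Z^{r_i}$.}
\end{equation}

\begin{definition}
Let $\CY$ be a factor. A \emph{$\CY$-weight} is a function $w\colon X\times\Z^m\to[0,1]$ such that each $w(\cdot,n)$ is $\CY$-measurable and, for almost every $x$, the sequence $w(x,\cdot)$ is a nilsequence with $\xi(w(x,\cdot))=1$.
\end{definition}

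A product of $\CY$-weights is a $\CY$-weight.

\section{Nil-plus-null decomposition with a uniform lower bound}

In this section we prove Proposition~\ref{prop:returns}, and we show how to average a weight over a factor.

\subsection{Homogeneous measures}
A probability measure on $Z=L/\Lambda$ is \emph{homogeneous} if it is invariant under a closed subgroup of $L$ that acts transitively on its support. Such a measure is determined by its support. Indeed, the stabilizer of the support is amenable, so it preserves a probability measure there, and a transitive action preserves at most one.

Fix a metric on $Z$. The following lemma is a form of the $\mathrm{IP}_r^*$-recurrence of nilsystems studied by Bergelson and Leibman \cite{BL18}.

\begin{lemma}\label{lem:ball}
For every $\ve>0$ there is $c=c(Z,\ve)>0$ such that $\nu(B(z,\ve))\ge c$ for every homogeneous measure $\nu$ and every point $z$ of its support.
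\end{lemma}

\begin{proof}
Let $L$ be $s$-step. The Host--Kra cubes of dimension $s+1$ form a closed subset of $Z^{\{0,1\}^{s+1}}$. This set contains all the points
$(l_1^{\epsilon_1}\cdots l_{s+1}^{\epsilon_{s+1}}z)_\epsilon$ with $l_i\in L$ and $z\in Z$, and any vertex of a cube is determined by the others \cite[Chapter 12]{HK18}. By compactness there is $\delta>0$ with the following property: if the vertices $\epsilon\ne0$ of a cube lie in a set of diameter at most $\delta$, then they lie within $\ve$ of the vertex $0$.

Partition $Z$ into finitely many sets of diameter at most $\delta$. Given $l_1,\ldots,l_R\in L$ and a non-empty $\alpha\subseteq[R]$, let $l_\alpha$ be the product of the $l_i$, $i\in\alpha$, in increasing order. Color $\alpha$ by the cell containing $l_\alpha z$. If $R=R(Z,\ve)$ is large, the finite form of Hindman's theorem \cite{H74} gives sets $\alpha_1,\ldots,\alpha_{s+1}$, with $\max\alpha_i<\min\alpha_{i+1}$, all of whose non-empty unions have the same color. Hence $l_{\alpha_1}z\in B(z,\ve)$.

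Now choose $l_1,\ldots,l_R$ independently at random from the transitive group preserving $\nu$, in such a way that each $l_iz$ has law $\nu$. This is possible by means of a Borel section. Then every $l_\alpha z$ has law $\nu$, and the union bound gives $1\le2^R\nu(B(z,\ve))$.
\end{proof}

\subsection{Projections of nilsequences}
Given a sequence of orbits $(a_k^nz_k)_n$ in nilmanifolds $Z_k$, $k\in\N$, consider the uniformly closed algebra generated by the sequences $\Phi(a_k^nz_k)$ with $\Phi\in C(Z_k)$. We call it a \emph{nil-algebra}. Nil-algebras are separable, and every countable set of nilsequences lies in one.

\begin{lemma}\label{lem:projection}
For every nil-algebra $\CB$ and every nilsequence $\psi$ there is a unique $\Pi_\CB\psi\in\CB$ with $\M((\psi-\Pi_\CB\psi)\phi)=0$ for all $\phi\in\CB$. The operator $\Pi_\CB$ is linear, positive, and does not increase the uniform norm.

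Moreover, the set of $[0,1]$-valued nilsequences is a union of Borel sets $\CC_j\subseteq[0,1]^{\Z^m}$, $j\in\N$, for which there are constants $c_j>0$ such that
\begin{equation}\label{eq:uniform}
\psi\in\CC_j,\quad\psi(n)\ge3/4\qquad\Longrightarrow\qquad\Pi_\CB\psi(n)\ge c_j\quad\text{for every }\CB .
\end{equation}
\end{lemma}

\begin{proof}
Uniqueness holds because a non-zero nilsequence has positive mean square. For existence, suppose first that $\psi(n)=\Psi(a^nz)$ is basic. Let $y_k(n)=(a_1^nz_1,\ldots,a_k^nz_k)$, and let $W_k$ be the closure of $\{(a^nz,y_k(n))\}$. This is an orbit of a closed subgroup $L_k$.

For $y$ in the closure of $\{y_k(n)\}$, the fiber $\{z'\in Z:(z',y)\in W_k\}$ is a compact orbit of the stabilizer of $y$ in $L_k$. Let $\nu_{k,y}$ be its homogeneous measure. The map $y\mapsto\nu_{k,y}$ is $L_k$-equivariant. It is therefore continuous, and it disintegrates the invariant measure of $W_k$. So
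\[
\psi_k(n)=\int\Psi\dd\nu_{k,y_k(n)}
\]
belongs to $\CB$, and $\psi-\psi_k$ is orthogonal to all continuous functions of $y_k(n)$.

For fixed $k$, the fibers are mutually diffeomorphic compact submanifolds of $Z$. For fixed $n$, the fiber over $y_k(n)$ decreases with $k$. The dimension, and then the number of components, are eventually constant in $k$. From that point on the fibers do not change, for all $n$ at once. Hence $\psi_k$ stabilizes, and
\begin{equation}\label{eq:formula}
\Pi_\CB\psi(n)=\int\Psi\dd\nu_n,
\end{equation}
where $\nu_n$ is a homogeneous measure whose support contains $a^nz$. Thus $\Pi_\CB$ is a positive contraction on basic nilsequences, and it extends to uniform limits.

Let $(Z,\Psi)$ range over a countable family containing, for each $Z$, a dense set of functions $\Psi\in C(Z,[0,1])$. Let $\CC(Z,\Psi,\eta)$ be the set of $\psi\in[0,1]^{\Z^m}$ such that $\sup_n|\psi(n)-\Psi(a^nz)|\le\eta$ for some $a$ and $z$. The pairs $(a,z)$ form a $\sigma$-compact space, so this set is $\sigma$-compact. The $[0,1]$-valued nilsequences form the set $\bigcap_{k}\bigcup_{Z,\Psi}\CC(Z,\Psi,1/k)$, which is therefore Borel. Let the $\CC_j$ be its intersections with the sets $\CC(Z,\Psi,1/8)$.

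If $\psi$ lies in one of these, then $\psi(n)\ge(\Psi-1/8)_+(a^nz)$ for all $n$. If $\psi(n)\ge3/4$, then $(\Psi-1/8)_+\ge1/4$ on a ball around $a^nz$ whose radius depends only on $\Psi$. Now \eqref{eq:uniform} follows from \eqref{eq:formula} and Lemma~\ref{lem:ball}.
\end{proof}

\subsection{Integrals of nilsequences}
The next lemma is a version of Leibman's decomposition \cite{L15} that identifies the nilsequence part.

\begin{lemma}\label{lem:nilnull}
Let $(\Omega,\rho)$ be a finite measure space, and let $(\psi_\omega)_{\omega\in\Omega}$ be uniformly bounded nilsequences with each $\psi_\omega(n)$ measurable in $\omega$. For every nil-algebra $\CB$, the map $\omega\mapsto\Pi_\CB\psi_\omega$ is Bochner integrable in $\CB$. One can choose $\CB$ so that
\[
n\mapsto\int h(\omega)\,\psi_\omega^\perp(n)\dd\rho(\omega),\qquad\text{where }\psi_\omega^\perp=\psi_\omega-\Pi_\CB\psi_\omega,
\]
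is null for every bounded measurable $h$.
\end{lemma}

\begin{proof}
Let $(\phi_k)$ be dense in $\CB$. The map $\phi\mapsto(\M(\phi\phi_k))_k$ is a continuous injection of $\CB$ into $\C^\N$, so it is a Borel embedding by the Lusin--Souslin theorem \cite{Kechris}. Its value at $\Pi_\CB\psi_\omega$ is $(\M(\psi_\omega\phi_k))_k$, which is measurable in $\omega$. This proves the first assertion.

The quantity $\int\M(|\Pi_\CB\psi_\omega|^2)\dd\rho$ is bounded and increases with $\CB$. Countably many nil-algebras lie in a common one, so some $\CB$ maximizes it. Any given nilsequence $\phi$ lies in a nil-algebra $\CB'\supseteq\CB$. By maximality, $\Pi_{\CB'}\psi_\omega=\Pi_\CB\psi_\omega$ for almost every $\omega$, and for these $\omega$ we have $\M(\psi_\omega^\perp\bar\phi)=0$. We apply this with $\phi=\psi_{\omega'}^\perp$. By bounded convergence and Fubini's theorem, the mean square of the sequence in the statement is
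\[
\iint h(\omega)\overline{h(\omega')}\,\M\big(\psi_\omega^\perp\overline{\psi_{\omega'}^\perp}\big)\dd\rho(\omega)\dd\rho(\omega')=0 .\qedhere
\]
\end{proof}

In the following proposition it is essential that $\kappa$ is chosen before $\CY$.

\begin{proposition}\label{prop:weights}
Let $\CY'$ be a factor, $w$ a $\CY'$-weight, and $A\in\CY'$ a set of positive measure. There are a subset $A'\subseteq A$ in $\CY'$ of positive measure and a constant $\kappa>0$ with the following property. Let $\CY$ be any factor, and put
\[
B_0=\{\E(\one_{A'}\mid\CY)\ge\mu(A')/2\}.
\]
Then there are a $\CY$-weight $w'$ and functions $\eta_n\ge0$, with $\lim_N\E_{n\in[N]^m}\int\eta_n\dd\mu=0$, such that
\[
\E\big(\one_{A'}\,w(\cdot,n)\mid\CY\big)\ge\kappa-\eta_n\qquad\text{a.e. on }B_0\cap\{w'(\cdot,n)>0\}.
\]
\end{proposition}

\begin{proof}
Choose $j$ such that $A'=\{x\in A:w(x,\cdot)\in\CC_j\}$ has positive measure, and put $\kappa=c_j\mu(A')/4$. Let $(\mu_x)$ be the disintegration over $\CY$, and let $\alpha_x(n)=\int_{A'}w(\omega,n)\dd\mu_x(\omega)$. For almost every $x$, Lemma~\ref{lem:nilnull} gives a nil-algebra $\CB$, depending on $x$, such that $\alpha_x$ differs by a null sequence from the $[0,1]$-valued nilsequence
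\[
\phi_x=\int_{A'}\Pi_\CB\big(w(\omega,\cdot)\big)\dd\mu_x(\omega).
\]
Since $\xi(w(\omega,\cdot))=1$, the bound \eqref{eq:uniform} gives $\xi(\Pi_\CB w(\omega,\cdot))\ge c_j$. The functional $\xi$ commutes with Bochner integrals. Hence $\xi(\phi_x)\ge c_j\mu_x(A')$, which is at least $2\kappa$ on $B_0$.

Consider the pairs $(\alpha,\phi)$ of $[0,1]$-valued sequences such that $\phi$ is a nilsequence and $\alpha-\phi$ is null. They form a Borel set, on which $\alpha$ determines $\phi$. By the Lusin--Souslin theorem, $\phi$ is a Borel function of $\alpha$. Thus $x\mapsto\phi_x(n)$ is $\CY$-measurable. It remains to put $\eta_n(x)=|\alpha_x(n)-\phi_x(n)|$, and to define
\[
w'(x,n)=\min\big\{1,(\phi_x(n)/\kappa-1)_+\big\}\quad\text{on }B_0,\qquad w'=1\quad\text{off }B_0 .\qedhere
\]
\end{proof}

\subsection{Returns in compact extensions}

\begin{proof}[Proof of Proposition~\ref{prop:returns}]
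Assume $|u|\le1$, and put $\psi_\omega(v)=u(T^v\omega)$. For almost every $x$ we may apply Lemma~\ref{lem:nilnull} on $\Z^r$ with $\rho=\mu_x$. Let $\CB$ and $\psi^\perp_\omega$ be as given there, and put
\[
\delta(x)=\int\M(|\psi_\omega^\perp|^2)\dd\mu_x(\omega)
=\lim_{N\to\infty}\E_{v\in[N]^r}\int\overline{\psi_\omega^\perp(v)}\;T^vu(\omega)\dd\mu_x(\omega).
\]
Given $\ve>0$, write $T^vu=\sum_ib_{v,i}f_i+\eta_v$, where the sum is of the form \eqref{eq:zonotope} and $\norm{\eta_v}_2\le\ve$. Each $b_{v,i}$ is constant $\mu_x$-almost everywhere. By Lemma~\ref{lem:nilnull}, the sum contributes nothing to the limit. Therefore
\[
\delta(x)\le2\liminf_{N\to\infty}\E_{v\in[N]^r}\E(|\eta_v|\mid\CY)(x).
\]
By Fatou's lemma, the right side has integral at most $2\ve$. Letting $\ve$ tend to $0$ along a sequence, we get $\delta(x)=0$ for almost every $x$.

For such $x$ we have $\psi_\omega=\Pi_\CB\psi_\omega\in\CB$ for $\mu_x$-almost every $\omega$. The sequence in the statement is then the Bochner integral $\int|\psi_\omega-\psi_\omega(0)|^2\dd\mu_x(\omega)$, so it belongs to $\CB$.
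\end{proof}

\section{Primitive extensions of nilpotent actions}

In this section we prove Proposition~\ref{prop:primitive}. Fix a factor $\CY\ne\CX$; all compactness is over $\CY$. Among the isolated subgroups $H$ with $\CK(H)\neq\CY$, choose one of maximal dimension. Such subgroups exist, because the trivial group is one.

If $c\notin H$ normalizes $H$, then $\CK(H)$ is $c$-invariant. Moreover $\CK(H)\wedge\CK(c)=\CY$, by maximality and Lemma~\ref{lem:compact}(i),(ii). So Lemma~\ref{lem:compact}(iii) gives, for such $c$,
\begin{equation}\label{eq:maximal}
\lim_{N\to\infty}\E_{t\in[N]}\norm{\E(v\cdot c^tu\mid\CY)}_2=0
\end{equation}
whenever $v\in L^\infty(\mu)$, $u\in L^\infty(\CK(H))$ and $\E(u\mid\CY)=0$. Every conjugate of $H$ has the same maximality property.

\subsection{A PET induction}

\begin{lemma}\label{lem:PET}
Let $u\in L^\infty(\CK(H))$ satisfy $\E(u\mid\CY)=0$. Let $h_j\colon\Z\to G$ be finitely many polynomial maps, none of them constant modulo $H$. Then for all $f_j\in L^\infty(\mu)$,
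\[
\lim_{N\to\infty}\E_{n\in[N]}\Big\lVert\E\Big(u\cdot\prod_jh_j(n)f_j\;\Big|\;\CY\Big)\Big\rVert_2=0 .
\]
\end{lemma}

\begin{proof}
\textit{1. The type of a family.}
Fix $D$ such that all the $h_j$ lie in $\CG_D$. We prove the lemma for all families in $\CG_D$. Let $\Gamma=\CG_D\rtimes\langle S\rangle$, with lower central series $\Gamma=\Gamma_1\supseteq\cdots\supseteq\Gamma_{b+1}=\{1\}$. Let $\hat H\le\Gamma$ be generated by $S$ and the $H$-valued elements of $\CG_D$. For $h\in\CG_D$ put
\[
\sigma(h)=hSh^{-1}=h\cdot h(\cdot+1)^{-1}\cdot S .
\]
Then $h$ is constant modulo $H$ if and only if $\sigma(h)\in\hat H$. If $\sigma(h)=\sigma(h')$, then $h'=hc$ for a constant $c$, and the two corresponding terms of the product can be merged. We may thus assume that the elements $s_j=\sigma(h_j)$ are distinct.

The lemma is trivial for the empty family. For a non-empty family, let $\lambda\le b$ be the largest integer such that every $s_j$ lies in $\hat H\Gamma_\lambda$. Let $\Sigma\neq\emptyset$ be the set of those $s_j$ that lie outside $\hat H\Gamma_{\lambda+1}$. For $s\in\Sigma$ and $i\in[b]$, let $W_i(s)$ be the number of cosets of $\Gamma_{i+1}$ that meet $\Sigma\cap s\Gamma_i$. Choose $s_k\in\Sigma$ for which $W=(W_1(s_k),\ldots,W_b(s_k))$ is lexicographically least.

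The \emph{type} of the family is $(b-\lambda,W)$. Types are ordered lexicographically, with the empty family first. We induct on the type, proving the statement for all $u$ and $f_j$ at once.

\smallskip
\textit{2. The van der Corput step.}
Let $\Phi_n=u\prod_{j\ne k}h_j(n)f_j$. On $X\times_\CY X$ consider the functions $\Xi_n=h_k(n)^{-1}(\Phi_n\otimes\bar\Phi_n)$. The square of the norm in the statement is $\int\Xi_n\cdot(f_k\otimes\bar f_k)$. With
\[
d_t(n)=h_k(n)h_k(n+t)^{-1},
\]
we have $\langle\Xi_n,\Xi_{n+t}\rangle=\norm{\E(\Phi_n\cdot d_t(n)\bar\Phi_{n+t}\mid\CY)}_2^2$. By van der Corput's lemma, it suffices to show that the Ces\`aro averages of
\[
\beta(t)=\limsup_{N\to\infty}\E_{n\in[N]}\big\lVert\E\big(u\cdot d_t(n)\bar u\cdot\Psi_{t,n}\mid\CY\big)\big\rVert_2
\]
tend to $0$, where
\[
\Psi_{t,n}=\prod_{j\ne k}h_j(n)f_j\cdot h_{j,t}(n)\bar f_j,\qquad h_{j,t}(n)=d_t(n)h_j(n+t).
\]

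\smallskip
\textit{3. The type decreases.}
For each $j\ne k$ choose $n_j$ with $h_j(n_j)h_j(n_j+1)^{-1}\notin H$. The map $t\mapsto h_{j,t}(n_j)h_{j,t}(n_j+1)^{-1}$ is polynomial, and it takes this value at $t=0$. By (G1), after discarding finitely many $t$, no $h_{j,t}$ is constant modulo $H$.

Since $s_k^t=d_tS^t$, every $h\in\CG_D$ satisfies
\begin{equation}\label{eq:conj}
\sigma\big(d_t\cdot h(\cdot+t)\big)=s_k^t\,\sigma(h)\,s_k^{-t}.
\end{equation}
We claim that the family $\{h_j,h_{j,t}:j\ne k\}$ has smaller type than the original one. We claim further that this stays true if we add any $h$ with $\sigma(h)\in\hat H\Gamma_{\lambda+1}\setminus\hat H$.

The element $s_k$ lies in $\hat H\Gamma_\lambda$, so it normalizes both $\hat H\Gamma_\lambda$ and $\hat H\Gamma_{\lambda+1}$. Hence the images under $\sigma$ of all members of the new family lie in $\hat H\Gamma_\lambda$. Those outside $\hat H\Gamma_{\lambda+1}$ form the set
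\[
\Sigma'=\big\{s,\ s_k^ts\,s_k^{-t}:\ s\in\Sigma\setminus\{s_k\}\big\}.
\]
If $\Sigma'$ is empty, then either the new family is empty or $\lambda$ has increased. Otherwise let $i$ be the largest index with $W_i(s_k)>1$. Then $\Sigma\cap s_k\Gamma_{i+1}=\{s_k\}$, and there is $s'\in\Sigma\cap s_k\Gamma_i$ with $s'\neq s_k$.

For every $i'$, conjugation by $s_k$ preserves $s_k\Gamma_{i'}$ and each coset of $\Gamma_{i'+1}$ inside it. For $i'\le i$ we have $s'\Gamma_{i'}=s_k\Gamma_{i'}$. Therefore $W_{i'}(s')$, computed in $\Sigma'$, is at most $W_{i'}(s_k)$, computed in $\Sigma$. For $i'=i$ the inequality is strict, because $\Sigma'$ does not meet $s_k\Gamma_{i+1}$. This proves the claim.

\smallskip
\textit{4. The second copy of $u$.}
Let $Q$ be the set of $t\in\Z$ such that $d_t$ takes values in a single coset $Hc_t$ with $c_t$ normalizing $H$. We have $d_{t+t'}(n)=d_t(n)d_{t'}(n+t)$. Hence $Q$ is a subgroup of $\Z$, and $t\mapsto Hc_t$ is a homomorphism on $Q$.

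Suppose that $t\notin Q$. Then there is $x\in H$ such that $h(n)=d_t(n)x^n$ is not constant modulo $H$. Indeed, if $d_t$ is not constant modulo $H$, take $x=1$. Otherwise $d_t$ has values in a coset $Hc$ with $cHc^{-1}\ne H$, and we take $x\in H$ with $cxc^{-1}\notin H$. By \eqref{eq:conj}, we have $\sigma(h)\in s_k^t\hat Hs_k^{-t}\subseteq\hat H\Gamma_{\lambda+1}$.

Approximate $x^{-n}\bar u$ by \eqref{eq:zonotope}. This approximates $d_t(n)\bar u=h(n)x^{-n}\bar u$, uniformly in $n$, by sums $\sum_ib_{n,i}\cdot h(n)v_i$ with $1$-bounded $\CY$-measurable coefficients. The coefficients can be taken out of the conditional expectation. By part 3 and the induction hypothesis, $\beta(t)=0$.

Suppose now that $t\in Q$. The function $c_t\bar u$ is $H$-compact. So $U_n=u\cdot d_t(n)\bar u$ is approximated, uniformly in $n$, by sums $\sum_ib_{n,i}\,uv_i$ with $v_i\in L^\infty(\CK(H))$. Apply the induction hypothesis to each $uv_i-\E(uv_i\mid\CY)$. It shows that $U_n$ may be replaced by $\E(U_n\mid\CY)$ in the definition of $\beta(t)$. Hence, with $C$ independent of $t$,
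\begin{equation}\label{eq:beta}
\beta(t)\le C\sup_{x\in H}\norm{\E(xu\cdot c_t\bar u\mid\CY)}_2 .
\end{equation}

If $Q=\{0\}$ we are done. Otherwise $Q=q\Z$ with $q\ge1$, and we may take $c_{qt}=c^t$, where $c=c_q$. If $c$ were in $H$, then $h_k(n)\in Hh_k(0)$ would hold for all $n\in q\Z$, and so for all $n$ by (G1). This is excluded, so $c\notin H$. Approximate the functions $xu$ in \eqref{eq:beta} by \eqref{eq:zonotope}, and apply \eqref{eq:maximal}. We find that the Ces\`aro averages of $\beta(qt)$ tend to $0$. This completes the induction.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:primitive}}
Let $\CY'$ be the join of the $\CK(H')$ over all conjugates $H'$ of $H$. This is a factor, and it strictly contains $\CY$. Given $\tau\in G$, let $\CY_\tau$ be the join of $\CY$ and of those $\CK(H')$ with $\tau\in H'$. Then $\CY_\tau\subseteq\CK(\tau)$. Call a function \emph{transverse} if it has the form
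\[
f=u\,u_1\cdots u_q,\qquad u\in L^\infty(\CK(H_0)),\quad\E(u\mid\CY)=0,\quad u_i\in L^\infty(\CK(H_i)),
\]
where $q\geq0$, the $H_i$ are conjugates of $H$, $\tau\notin H_0$, and $H_i\ne H_0$ for $i\ge1$.

Products of functions from the various $\CK(H')$ span a dense subspace of $L^2(\CY')$. In such a product, split each term with $\tau\notin H'$ into its conditional expectation on $\CY$ and a remainder. This shows that $L^\infty(\CY_\tau)$ and the transverse functions together span a dense subspace of $L^2(\CY')$.

We claim that $\int fF\dd\mu=0$ for every transverse $f$ and every dual function $F$ for $\tau$. Let $F$ be as in \eqref{eq:dual}, and put $\gamma(n)=\int f\prod_jh_j(n)f_j\dd\mu$. By (G2), no $h_j$ is constant modulo $H_0$. By (G1), there is $v\in\Z^k$ with $h_j(v)h_j(0)^{-1}\notin H_0$ for all $j$. By (G1) again, for all $n$ outside a set of density zero, none of the maps $t\mapsto h_j(n+tv)$ is constant modulo $H_0$.

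Fix such an $n$. The groups $H_i$ and $H_0$ are distinct and have the same dimension, so we can pick $x_i\in H_i\setminus H_0$. The map $t\mapsto x_i^t$ is not constant modulo $H_0$. Write $u_i=x_i^t(x_i^{-t}u_i)$, and approximate $x_i^{-t}u_i$ by \eqref{eq:zonotope}, for one $i$ at a time. Lemma~\ref{lem:PET}, applied with $H_0$ in place of $H$, gives
\[
\lim_{M\to\infty}\E_{t\in[M]}\gamma(n+tv)=0 .
\]
On the other hand, by \eqref{eq:walsh}, the averages $\E_{n\in[N]^k}\gamma(n+tv)$ converge to $\int fF\dd\mu$ uniformly in $t$. Averaging over $t$ and then letting $N\to\infty$ proves the claim.

Taking $F=1$, we see that transverse functions have integral zero. They remain transverse under conjugation, and under multiplication by bounded functions from $\CY$ or from any $\CK(H')$ with $\tau\in H'$. Hence they are orthogonal to $L^2(\CY_\tau)$. By the claim they are also orthogonal to $L^2(\CD(\tau))$.

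Thus, for $F\in L^\infty(\CD(\tau))$, the function $\E(F\mid\CY')-\E(F\mid\CY_\tau)$ is orthogonal to a dense subspace of $L^2(\CY')$. So $\E(F\mid\CY')=\E(F\mid\CY_\tau)$, which is $\tau$-compact.\qed

\section{Characteristic factors}

In this section we prove Theorem~\ref{thm:dual}.

\begin{lemma}\label{lem:rigid}
Let $\CE\subseteq\CA\subseteq\CD(\tau)$ be $\tau$-invariant $\sigma$-algebras, and let $V$ be the space of $F\in L^\infty(\CA)$ with $\E(F\mid\CE)=0$. Suppose that $\norm{\E(\bar F\cdot\tau^nF\mid\CE)}_2\to0$ for every $F\in V$. Then $\CA=\CE$.
\end{lemma}

\begin{proof}
By Zorn's lemma there is a maximal factor $\CY$ such that $\E(F\mid\CY)=0$ for all $F\in V$. It suffices to show that $\CY=\CX$. If not, let $\CY'$ be given by Proposition~\ref{prop:primitive}.

Let $F\in V$. Since $\bar F\cdot\tau^nF-\E(\bar F\cdot\tau^nF\mid\CE)$ lies in $V$, we have
\[
\E(\bar F\cdot\tau^nF\mid\CY)=\E\big(\E(\bar F\cdot\tau^nF\mid\CE)\mid\CY\big)\longrightarrow0 .
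\]
By Lemma~\ref{lem:compact}(iii), $F$ is orthogonal to every function that is $\tau$-compact over $\CY$. One such function is $\E(F\mid\CY')$, so $\E(F\mid\CY')=0$. This contradicts the maximality of $\CY$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dual}]
By \eqref{eq:ZinD}, it remains to show that a dual function $F$ as in \eqref{eq:dual} is $\CZ(\tau)$-measurable.

\smallskip
\textit{1. A larger system.}
Choose $D$ so large that the maps
\[
\tilde h_j(n,n')\colon a\mapsto h_j(n+an'),\qquad n,n'\in\Z^k,
\]
belong to $\tilde G=\CG_D$. Each $\tilde h_j\colon\Z^{2k}\to\tilde G$ is polynomial. Let $\tilde\tau\in\tilde G$ be the map $a\mapsto\tau^a$.

Let $\tilde X=X^{\tilde G}$. For $\gamma\in\tilde G$ and a function $f$ on $X$, let $\gamma f$ denote $f$ evaluated at the coordinate $\gamma$. We identify $f$ with $1f$. By Walsh's theorem, the formula
\begin{equation}\label{eq:joining}
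\int\prod_j\gamma_jf_j\dd\tilde\mu=\lim_{M\to\infty}\E_{a\in[M]}\int\prod_j\gamma_j(a)f_j\dd\mu
\end{equation}
defines a coupling $\tilde\mu$ of countably many copies of $\mu$. Since $\mu$ is $G$-invariant, the rule $\gamma'(\gamma f)=(\gamma'\gamma)f$ defines a measure-preserving action of $\tilde G$. All the preceding results apply to this action.

\smallskip
\textit{2. The function $F$ is a dual function for $\tilde\tau$.}
By \eqref{eq:joining},
\begin{multline*}
\Big\lVert\E_{n,n'\in[N]^k}\prod_j\tilde h_j(n,n')f_j-F\Big\rVert_{L^2(\tilde\mu)}^2\\
=\lim_{M\to\infty}\E_{a\in[M]}\Big\lVert\E_{n,n'\in[N]^k}\prod_jh_j(n+an')f_j-F\Big\rVert_{L^2(\mu)}^2 .
\end{multline*}
By \eqref{eq:walsh}, this tends to $0$ as $N\to\infty$.

We must check that $\tilde h_j$ spans $\tilde\tau$. Let $Y=(\partial h_j/\partial n_i)(n)\,h_j(n)^{-1}$ be one of the generators of $\fl(h_j)$. Differentiate $\tilde h_j$ at the point $(n,0)$, in the variables $n_i$ and $n_i'$. We find that $\fl(\tilde h_j)$ contains the two maps $a\mapsto Y$ and $a\mapsto aY$. Hence the subspace
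\[
\big\{Y'\in\fl(h_j):\ (a\mapsto aY')\in\fl(\tilde h_j)\big\}
\]
contains the generators of $\fl(h_j)$ and is closed under brackets with them. It is therefore all of $\fl(h_j)$. Taking $Y'=\log\tau$ gives $\log\tilde\tau\in\fl(\tilde h_j)$.

The same argument applies to each function in (Z1), with the same group $\tilde G$. So $\CD(\tilde\tau)$ also contains $\CZ(\tau)$, viewed as a $\sigma$-algebra on $\tilde X$.

\smallskip
\textit{3. Conclusion.}
Let $\CE=\bigvee_{i\in\Z}\tilde\tau^i\CZ(\tau)$, and let $\CA$ be generated by $\CE$ and the functions $\tilde\tau^iF$. By part 2, $\CE\subseteq\CA\subseteq\CD(\tilde\tau)$. Let $\varphi_i$ be finitely many bounded functions on $X$. Testing against products $\prod_i\tilde\tau^iz_i$ with $z_i\in L^\infty(\CZ(\tau))$, we obtain from \eqref{eq:joining} and (Z3) that
\begin{equation}\label{eq:bernoulli}
\E\Big(\prod_i\tilde\tau^i\varphi_i\;\Big|\;\CE\Big)=\prod_i\tilde\tau^i\,\E(\varphi_i\mid\CZ(\tau)).
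\end{equation}
If $\Phi$ and $\Psi$ are two such products, then for large $n$ the products $\Phi$ and $\tilde\tau^n\Psi$ involve disjoint sets of indices. For these $n$,
\[
\E(\Phi\cdot\tilde\tau^n\Psi\mid\CE)=\E(\Phi\mid\CE)\cdot\tilde\tau^n\E(\Psi\mid\CE).
\]
By approximation, the hypothesis of Lemma~\ref{lem:rigid} holds for $\tilde\tau$. So $F$ is $\CE$-measurable, and \eqref{eq:bernoulli} gives $F=\E(F\mid\CE)=\E(F\mid\CZ(\tau))$.
\end{proof}

\section{Proof of the lifting property}

\begin{definition}
A factor $\CY$ is \emph{recurrent} if
\begin{equation}\label{eq:recurrent}
\liminf_{N\to\infty}\E_{n\in[N]^m}\int w(\cdot,n)\,\one_{A_0}\prod_{i=1}^\ell T_i^{P_i(n)}\one_{A_i}\dd\mu>0
\end{equation}
whenever $w$ is a $\CY$-weight, $A_0\in\CY$, $A_i\in\CY\wedge\CZ(T_i)$ for $i\in[\ell]$, and $\mu(A_0\cap\cdots\cap A_\ell)>0$.
\end{definition}

\begin{proposition}\label{prop:lift}
A factor $\CY'$ is recurrent in each of the following cases.
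\begin{enumerate}[(i)]
\item It is the join of an increasing sequence of recurrent factors $\CY_k$.
\item It contains a recurrent factor $\CY$ such that, for every $i\in[\ell]$, all functions in $L^\infty(\CY'\wedge\CZ(T_i))$ are $T_i(\Z^{r_i})$-compact over $\CY$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $w,A_0,\ldots,A_\ell$ be given on $\CY'$. Apply Proposition~\ref{prop:weights} to $w$ and $A_0\cap\cdots\cap A_\ell$. This gives $A'$ and $\kappa$. It also gives, for each factor $\CY$, a set $B_0$, a weight $w'$ and errors $\eta_n$. Put $\ve=\kappa/(6\ell)$.

\smallskip
\textit{1. A sufficient condition.}
Suppose that we have a recurrent factor $\CY$, sets $B_i\in\CY\wedge\CZ(T_i)$ and $\CY$-weights $w_i$, for $i\in[\ell]$, with two properties. First, $B=B_0\cap\cdots\cap B_\ell$ has positive measure. Second, for all $i$ and $n$,
\begin{equation}\label{eq:loss}
\E\big(\one_{A'}(1-T_i^{P_i(n)}\one_{A_i})\mid\CY\big)\le3\ve
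\quad\text{where}\quad w_i(\cdot,n)\,\one_{B_i}\,T_i^{P_i(n)}\one_{B_i}>0 .
\end{equation}
Consider the $\CY$-measurable functions
\[
R_n=w'(\cdot,n)\,\one_B\prod_{i=1}^\ell w_i(\cdot,n)\,T_i^{P_i(n)}\one_{B_i},
\]
which take values in $[0,1]$. The integrand in \eqref{eq:recurrent} is non-negative, and it is at least
\[
\one_{A'}\,w(\cdot,n)-\sum_{i=1}^\ell\one_{A'}\big(1-T_i^{P_i(n)}\one_{A_i}\big).
\]
So its conditional expectation on $\CY$ is at least $\kappa/2-\eta_n$ wherever $R_n>0$. The integral in \eqref{eq:recurrent} is therefore at least
\[
\frac\kappa2\int R_n\dd\mu-\int\eta_n\dd\mu .
\]
The first term has positive lower average, because $\CY$ is recurrent. The second has average zero. Thus \eqref{eq:recurrent} holds.

\smallskip
\textit{2. Case (i).}
Take $\CY=\CY_k$, $w_i=1$, and $B_i=\{\E(\one_{A_i}\mid\CY_k)\ge1-\ve\}$. By (Z2), $B_i\in\CZ(T_i)$. Since $\CY_k$ is invariant, \eqref{eq:loss} holds. Neither $A'$ nor $\ve$ depends on $k$. So, by martingale convergence, almost every point of $A'$ lies in $B$ for all large $k$. Hence $\mu(B)>0$ for some $k$.

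\smallskip
\textit{3. Case (ii).}
We have $\mu(B_0)\ge\mu(A')/2$. By (Z4), we can approximate $\one_{A_i}$ in $L^1$ by a function $u_i\in L^\infty(\CY'\wedge\CZ(T_i))$ whose $T_i$-orbits are almost surely nilsequences. Put
\[
B_i=\big\{\E(|u_i-\one_{A_i}|\mid\CY)\le\ve\big\}.
\]
By (Z2), $B_i\in\CY\wedge\CZ(T_i)$. By Markov's inequality, $\mu(B)>0$ once the approximations are close enough.

By Proposition~\ref{prop:returns}, $\phi_{i,x}(v)=\E(|T_i^vu_i-u_i|^2\mid\CY)(x)$ is a nilsequence for almost every $x$. It vanishes at $v=0$. By \eqref{eq:xi},
\[
w_i(x,n)=\big(1-\ve^{-2}\phi_{i,x}(P_i(n))\big)_+
\]
is a $\CY$-weight. On the set described in \eqref{eq:loss}, each of the three functions
\[
|\one_{A_i}-u_i|,\qquad|u_i-T_i^{P_i(n)}u_i|,\qquad T_i^{P_i(n)}|u_i-\one_{A_i}|
\]
has conditional expectation at most $\ve$. Since $A'\subseteq A_i$, their sum dominates $\one_{A'}(1-T_i^{P_i(n)}\one_{A_i})$. This proves \eqref{eq:loss}.
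\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:structured}]
The trivial factor is recurrent, because a non-negative nilsequence that is not identically zero has positive mean. Since $L^2(\mu)$ is separable, the join of a chain of factors is the join of an increasing sequence taken from the chain. By Proposition~\ref{prop:lift}(i) and Zorn's lemma, there is a maximal recurrent factor $\CY$.

Suppose that $\CY\ne\CX$, and let $\CY'$ be given by Proposition~\ref{prop:primitive}. By \eqref{eq:ZinD}, every function in $L^\infty(\CY'\wedge\CZ(T_i))$ is $T_i^{e_k}$-compact over $\CY$ for each $k$. By Lemma~\ref{lem:compact}(ii), it is $T_i(\Z^{r_i})$-compact. Proposition~\ref{prop:lift}(ii) now shows that $\CY'$ is recurrent, which is a contradiction. Hence $\CX$ is recurrent, and the theorem is the case $w=1$ of \eqref{eq:recurrent}.
\end{proof}

\begin{proof}[Proof of Theorem A$^*$]
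For bounded $f_0,\ldots,f_\ell$ and $i\in[\ell]$, we have
\[
\lim_{N\to\infty}\E_{n\in[N]^m}\int\prod_{j=0}^\ell g_j(n)f_j\dd\mu=\int f_i\,F_i\dd\mu,
\]
where
\[
F_i=\lim_{N\to\infty}\E_{n\in[N]^m}\prod_{j\ne i}g_i(n)^{-1}g_j(n)f_j .
\]
By hypothesis, $F_i$ is a dual function for each $T_i^{e_k}$. By Theorem~\ref{thm:dual}, it is $\CZ(T_i)$-measurable. So the limit does not change when $f_i$ is replaced by $\E(f_i\mid\CZ(T_i))$.

Start from $f_0=\cdots=f_\ell=\one_A$, and make this replacement for $i=1,\ldots,\ell$ in turn. Each function $\E(\one_A\mid\CZ(T_i))$ is positive almost everywhere on $A$. Hence there is $\delta>0$ such that the sets $A_i=\{\E(\one_A\mid\CZ(T_i))\ge\delta\}$ satisfy $\mu(A\cap A_1\cap\cdots\cap A_\ell)>0$. The limit is at least $\delta^\ell$ times the limit in Theorem~\ref{thm:structured} with $A_0=A$, so it is positive.
\end{proof}

It remains to verify the spanning hypothesis. In the next lemma $j=0$ is allowed, with $r_0=0$.

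\begin{lemma}\label{lem:span}
If the constant $1$ and the coordinates of $P_i$ and $P_j$ are linearly independent, then $g_i^{-1}g_j$ spans every element of $T_i(\Z^{r_i})$.
\end{lemma}

\begin{proof}
Write $\log T_i^v=Y_i(v)$ with $Y_i$ linear, and define $Y_j$ in the same way. Let $\fk$ be the rational Lie algebra generated by the images of $Y_i$ and $Y_j$. The generators of $\fl(g_i^{-1}g_j)$ are
\[
-Y_i\Big(\frac{\partial P_i}{\partial n_k}(n)\Big)+g_i(n)^{-1}\,Y_j\Big(\frac{\partial P_j}{\partial n_k}(n)\Big)\,g_i(n).
\]
They lie in $\fk$, and the conjugation can be omitted modulo $[\fk,\fk]$. The vectors $\frac{\partial}{\partial n_k}(P_i,P_j)(n)$ span $\Q^{r_i+r_j}$, since no non-trivial linear combination of the coordinates is constant. Hence $\fl(g_i^{-1}g_j)+[\fk,\fk]=\fk$. As $\fk$ is nilpotent, it follows that $\fl(g_i^{-1}g_j)=\fk$.
\end{proof}

\begin{proof}[Proof of Theorem A]
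The group generated by the Koopman operators of $T_1,\ldots,T_\ell$ is a quotient of a free nilpotent group $G$ on $\ell$ generators, and $G$ is torsion-free. Regard $T_i$ as the $i$-th generator of $G$, and take $r_i=1$ and $P_i=p_i$. By pairwise independence and Lemma~\ref{lem:span}, Theorem A$^*$ applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{B87} V.~Bergelson. Weakly mixing PET. \emph{Ergodic Theory Dynam. Systems} 7 (1987), 337--349.

\bibitem{B00} V.~Bergelson. Ergodic theory and Diophantine problems. In \emph{Topics in Symbolic Dynamics and Applications}, London Math. Soc. Lecture Note Ser. 279, Cambridge Univ. Press, 2000, 167--205.

\bibitem{BL96} V.~Bergelson and A.~Leibman. Polynomial extensions of van der Waerden's and Szemer\'edi's theorems. \emph{J. Amer. Math. Soc.} 9 (1996), 725--753.

\bibitem{BL18} V.~Bergelson and A.~Leibman. $\mathrm{IP}_r^*$-recurrence and nilsystems. \emph{Adv. Math.} 339 (2018), 642--656.

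\bibitem{BLL08} V.~Bergelson, A.~Leibman, and E.~Lesigne. Intersective polynomials and the polynomial Szemer\'edi theorem. \emph{Adv. Math.} 219 (2008), 369--388.

\bibitem{CFH11} Q.~Chu, N.~Frantzikinakis, and B.~Host. Ergodic averages of commuting transformations with distinct degree polynomial iterates. \emph{Proc. Lond. Math. Soc.} 102 (2011), 801--842.

\bibitem{Fr04} N.~Frantzikinakis. The structure of strongly stationary systems. \emph{J. Anal. Math.} 93 (2004), 359--388.

\bibitem{FrKu25} N.~Frantzikinakis and B.~Kuca. Joint ergodicity for commuting transformations and applications to polynomial sequences. \emph{Invent. Math.} 239 (2025); arXiv:2207.12288.

\bibitem{FrKu25b} N.~Frantzikinakis and B.~Kuca. Ergodic averages for sparse corners. Preprint, 2025, arXiv:2510.27627.

\bibitem{FLW12} N.~Frantzikinakis, E.~Lesigne, and M.~Wierdl. Random sequences and pointwise convergence of multiple ergodic averages. \emph{Indiana Univ. Math. J.} 61 (2012), 585--617.

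\bibitem{FS26} N.~Frantzikinakis and D.~Sclosa. Multidimensional Szemer\'edi theorem for pairwise independent jointly intersective polynomials. Preprint, 2026, arXiv:2610.18657.

\bibitem{Fu77} H.~Furstenberg. Ergodic behavior of diagonal measures and a theorem of Szemer\'edi on arithmetic progressions. \emph{J. Anal. Math.} 31 (1977), 204--256.

\bibitem{Fu81} H.~Furstenberg. \emph{Recurrence in Ergodic Theory and Combinatorial Number Theory}. Princeton Univ. Press, 1981.

\bibitem{FK78} H.~Furstenberg and Y.~Katznelson. An ergodic Szemer\'edi theorem for commuting transformations. \emph{J. Anal. Math.} 34 (1978), 275--291.

\bibitem{H74} N.~Hindman. Finite sums from sequences within cells of a partition of $\N$. \emph{J. Combin. Theory Ser. A} 17 (1974), 1--11.

\bibitem{HK05} B.~Host and B.~Kra. Nonconventional ergodic averages and nilmanifolds. \emph{Ann. of Math.} 161 (2005), 397--488.

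\bibitem{HK18} B.~Host and B.~Kra. \emph{Nilpotent Structures in Ergodic Theory}. Math. Surveys Monogr. 236, Amer. Math. Soc., 2018.

\bibitem{JM26} A.~Jamneshan and S.~Machado. The non-ergodic Host--Kra--Ziegler structure theorem for $\Z^d$-actions via measurable selections. Preprint, 2026.

\bibitem{Kechris} A.~S. Kechris. \emph{Classical Descriptive Set Theory}. Springer, 1995.

\bibitem{KKS26} A.~Koutsogiannis, B.~Kuca, and W.~Sun. Structure of 2-step nilpotent ergodic averages for distinct-degree polynomials. Preprint, 2026, arXiv:2607.29368.

\bibitem{L98} A.~Leibman. Multiple recurrence theorem for measure preserving actions of a nilpotent group. \emph{Geom. Funct. Anal.} 8 (1998), 853--931.

\bibitem{L05a} A.~Leibman. Pointwise convergence of ergodic averages for polynomial sequences of translations on a nilmanifold. \emph{Ergodic Theory Dynam. Systems} 25 (2005), 201--213.

\bibitem{L05b} A.~Leibman. Pointwise convergence of ergodic averages for polynomial actions of $\Z^d$ by translations on a nilmanifold. \emph{Ergodic Theory Dynam. Systems} 25 (2005), 215--225.

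\bibitem{L15} A.~Leibman. Nilsequences, null-sequences, and multiple correlation sequences. \emph{Ergodic Theory Dynam. Systems} 35 (2015), 176--191.

\bibitem{Segal} D.~Segal. \emph{Polycyclic Groups}. Cambridge Univ. Press, 1983.

\bibitem{TZ16} T.~Tao and T.~Ziegler. Concatenation theorems for anti-Gowers-uniform functions and Host--Kra characteristic factors. \emph{Discrete Anal.} 2016, Paper No. 13.

\bibitem{W12} M.~N. Walsh. Norm convergence of nilpotent ergodic averages. \emph{Ann. of Math.} 175 (2012), 1667--1688.

\bibitem{ZK16} P.~Zorin-Kranich. Norm convergence of multiple ergodic averages on amenable groups. \emph{J. Anal. Math.} 130 (2016), 219--241.

\end{thebibliography}

\end{document}
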